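\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{microtype,hyperref}
\hypersetup{colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}{Claim}
\newcommand{\X}{\mathcal{X}}
\newcommand{\N}{\mathcal{N}}

\title{Hadwiger's Conjecture and its Odd Variant\\ Hold up to a Factor of Three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that for every $t\ge 2$, every graph with no $K_t$ minor, and even every graph with no odd $K_t$ minor, is $(3t-3)$-colorable.

The proofs are elementary, use no earlier results, and give a polynomial-time algorithm.
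\end{abstract}

\section{Introduction}

The \emph{Hadwiger number} $h(G)$ of a graph $G$ is the order of a largest complete minor of $G$. Much of the theory of graph coloring has grown around the question of how large the chromatic number $\chi(G)$ can be in terms of $h(G)$. In 1943 Hadwiger proposed the following answer.

\begin{conjecture}[Hadwiger~\cite{Had}]\label{con:had}
The inequality $\chi(G)\le h(G)$ holds for all graphs $G$.
\end{conjecture}

The inequality is true when $h(G)\le 5$, by a theorem of Robertson, Seymour and Thomas~\cite{RST}. For large $h=h(G)$, the bound $O(h\sqrt{\log h})$ of Kostochka~\cite{Kos} and Thomason~\cite{Tho} stood for more than thirty years. It was improved in turn by Norin, Postle and Song~\cite{NPS}, Delcourt and Postle~\cite{DP}, and Liu and Luo~\cite{LL}. Norin and Steiner~\cite{NS} then proved the \emph{Linear Hadwiger conjecture}, that $\chi(G)\le C\cdot h(G)$ for an absolute constant $C$. They estimate their constant at about $10^{100}$, and expected that substantially new ideas would be needed to reach even $C=100$. A linear bound for list coloring was obtained by OpenAI~\cite{OAIlist}. Building on that proof, Postle and Wood~\cite{PW} reached $C=200$ in a paper of some ninety pages, and $C=30$ in its revised version.

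Conjecture~\ref{con:had} itself has meanwhile been disproved by OpenAI~\cite{OAIcounter}, and a refinement of the construction due to Ryan shows that $C\ge 3/2$ (see~\cite[Section~1.1]{PW}). What remains of Hadwiger's problem is thus to find the best constant, which was known to lie between $3/2$ and $30$. We determine it up to a factor of two.

\begin{theorem}\label{thm:main}
The inequality $\chi(G)\le 3h(G)$ holds for all graphs $G$.
\end{theorem}

There is no error term and no assumption that $h(G)$ is large. The proof takes about a page. It needs no reduction to small graphs, no density or linkage theorem, no linear programming and no probability. It also gives two strengthenings, neither of which follows from Theorem~\ref{thm:main}.

The first concerns odd minors. Let $h_o(G)$ be the largest $t$ for which $G$ has an odd $K_t$ minor; the definition is recalled in Section~\ref{sec:odd}. We have $h_o(G)\le h(G)$, and the gap can be arbitrarily large, since $h_o(G)\le 2$ for bipartite $G$. The Odd Hadwiger conjecture of Gerards and Seymour, that $\chi(G)\le h_o(G)$, was disproved by K\"uhn, Sauermann, Steiner and Wigderson~\cite{KSSW}, again with ratios tending to $3/2$. Steiner~\cite{Ste} showed that bounds for ordinary minors transfer to odd minors at the cost of a factor two, so~\cite{PW} gives $\chi(G)\le 60h_o(G)$. We obtain the constant $3$ here as well.

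\begin{theorem}\label{thm:odd}
The inequality $\chi(G)\le 3h_o(G)$ holds for all graphs $G$.
\end{theorem}

The second strengthening gives more information about both the minor and the coloring. Call a sequence $(X_1,\ldots,X_t)$ of disjoint connected vertex sets a \emph{weakly dominating $K_t$-model} if each $X_j$ contains a vertex which has a neighbor in every one of $X_1,\ldots,X_{j-1}$. Asking this of all vertices of $X_j$ gives the dominating models of Illingworth and Wood~\cite{IW}. A weakly dominating $K_t$-model yields a $K_t$ minor. The converse fails badly: cubic graphs can have arbitrarily large complete minors, but never have a weakly dominating $K_5$-model.

\begin{theorem}\label{thm:weak}
Let $t\ge 1$, and let $G$ be a graph with no weakly dominating $K_{t+1}$-model. Then $V(G)$ can be partitioned into $2t$ possibly empty sets, of which $t$ are independent and the other $t$ induce subgraphs of maximum degree at most one.
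\end{theorem}

For these graphs, the best earlier bound on the chromatic number that we are aware of is $O(t\log^2t)$, which follows from a theorem of Gir\~ao, Norin, Tamitegama and Tan~\cite{GNTT} on dominating models. Theorem~\ref{thm:weak} also shows that $K_t$-minor-free graphs have $(2t-2)$-colorings whose monochromatic components have at most two vertices. Van den Heuvel and Wood~\cite{HW} had obtained components of order at most $\lceil (t-2)/2\rceil$ with the same number of colors, for $t\ge4$.

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:weak}]
We may assume that $G$ is non-null. Apply Theorem~\ref{thm:weak} with $t=h(G)$. Use one color on each of the first $t$ sets and two colors on each of the others.
\end{proof}

All our arguments are constructive, and we record the following consequence.

\begin{corollary}\label{cor:alg}
There is a deterministic polynomial-time algorithm which, given a non-null graph $G$, returns an integer $t$, an odd $K_t$ minor of $G$, and a proper coloring of $G$ with at most $3t$ colors.
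\end{corollary}

\paragraph*{Earlier ideas.}
We build partitions into connected sets greedily, keeping the parts that surround each unexplored component pairwise adjacent. This is the \emph{chordal partition} method with which Reed and Seymour~\cite{RS} proved that the fractional chromatic number is at most $2h(G)$. A related argument appears in Andreae's work on pursuit games~\cite{And}, and Kawarabayashi and Reed~\cite{KR} extended the fractional bound to odd minors. Minimal connected sets meeting given neighborhoods, and the parities of paths within them, are used in~\cite{RS,HW}. Arranging that a vertex sees both sides of a connected bipartite set is the device behind~\cite{Ste}. The new idea of this paper is to grow \emph{two} chordal partitions of the same set at once, so that each colors the vertices which the other needs for connectivity.

\paragraph*{Organization.}
We prove Theorem~\ref{thm:weak} in Section~\ref{sec:two}, and Theorem~\ref{thm:odd} and Corollary~\ref{cor:alg} in Section~\ref{sec:odd}. Both sections open with an overview. A reader interested only in Theorem~\ref{thm:main} can stop after Section~\ref{sec:two}. Section~\ref{sec:conc} discusses what is left open.

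\paragraph*{Notation.}
Graphs are finite and simple, and $[t]=\{1,\ldots,t\}$. A set $X\subseteq V(G)$ is \emph{connected} if it is non-empty and $G[X]$ is connected. We write $N(X)$ for the set of vertices outside $X$ with a neighbor in $X$. Two disjoint sets \emph{touch} if some edge joins them, and a vertex $v$ touches $X$ if $v\in N(X)$. For $W\subseteq V(G)$, a \emph{region} of $W$ is the vertex set of a component of $G-W$. If $\X$ is a partition of $W$ and $C$ is a region of $W$, then $\X(C)$ is the set of parts of $\X$ that touch $C$. The \emph{length} of a path is its number of edges. A \emph{chord} of a path $P$ is an edge outside $E(P)$ with both ends in $V(P)$.

\section{Two chordal partitions}\label{sec:two}

In this section we prove Theorem~\ref{thm:weak}. Fix $t\ge1$ and a graph $G$ with no weakly dominating $K_{t+1}$-model.

\subsection{Proof overview}

Suppose that a set $W$ of vertices has been divided into connected parts, and that the parts touching any one region touch each other. These parts form a complete minor, so $t$ labels are enough to tell them apart. We would like to use the label of a part as the color of its vertices. The difficulty is that a part $X$ can grow only through a vertex $v$ adjacent to it, and this is exactly the kind of vertex on which the color of $X$ may be forbidden. Giving each part several colors does not help: Scott, Seymour and Wood~\cite{SSW} constructed graphs in which every chordal partition has a part containing a large clique.

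We therefore keep two such partitions of $W$, with disjoint palettes. Each vertex of $W$ lies in one part of each, and takes its color from just one of the two. Suppose that in some region we find an induced path $p_1\ldots p_k$ with $k\ge2$, a part $X_1$ of the first partition that touches the path only at $p_1$, and a part $X_2$ of the second that touches it only at $p_k$. Then both parts can absorb the whole path. The color of $X_2$ is available at $p_1$, the color of $X_1$ is available at $p_k$, and both are available in between. Alternating the two colors leaves at most one monochromatic edge.

Such a path exists unless some vertex can start a new part in one of the partitions. This is a consequence of the following simple fact, applied to the neighborhoods of the parts of both partitions together.

\begin{lemma}\label{lem:private}
Let $H$ be a connected graph, and let $\N$ be a non-empty family of non-empty subsets of $V(H)$. Then some connected set $Y\subseteq V(H)$ meets every member of $\N$, and meets some member in exactly one vertex.
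\end{lemma}

\begin{proof}
Let $Y$ be a minimal connected set meeting every member of $\N$; such a set exists because $V(H)$ is connected. If $|Y|=1$ we are done. Otherwise let $v$ be a leaf of a spanning tree of $H[Y]$. Then $Y\setminus\{v\}$ is connected, so it misses some $N\in\N$. Hence $Y\cap N=\{v\}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:weak}}

A \emph{tiling} of $W\subseteq V(G)$ is a linearly ordered partition $\X$ of $W$ into connected sets, called \emph{tiles}. Each tile has a \emph{label} in $[t]$ and a distinguished vertex, its \emph{root}, subject to the following conditions.
\begin{itemize}
\item[(T1)] Tiles that touch have different labels.
\item[(T2)] If $C$ is a region of $W$, the tiles $X,X'$ lie in $\X(C)$, and $X$ precedes $X'$, then the root of $X'$ has a neighbor in $X$.
\end{itemize}
There are two ways to enlarge a tiling.

\begin{lemma}\label{lem:grow}
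Let $\X$ be a tiling of $W$, and let $C$ be a region of $W$.
\begin{itemize}
\item[(a)] If a connected set $B\subseteq C$ touches a tile $X$, then replacing $X$ by $X\cup B$, with the same position, root and label, gives a tiling of $W\cup B$.
\item[(b)] If $v\in C$ touches every tile in $\X(C)$, then appending $B=\{v\}$ as a last tile, with a suitable label, gives a tiling of $W\cup B$.
\end{itemize}
\end{lemma}

\begin{proof}
In both cases, every tile of $\X$ that touches $B$ lies in $\X(C)$.

We first check (T1). In (a) we have $X\in\X(C)$, so by (T2) every other tile that touches $B$ already touches $X$. In (b), the tiles of $\X(C)$ in their order, followed by $\{v\}$, form a weakly dominating model. Hence $|\X(C)|\le t-1$, and we give $\{v\}$ a label not used on $\X(C)$.

For (T2), let $C'$ be a region of $W\cup B$. If $C'\not\subseteq C$, then $C'$ is a region of $W$ that does not touch $B$, and the condition is inherited. If $C'\subseteq C$, then each tile touching $C'$ is either a member of $\X(C)$, possibly enlarged, or the new tile $\{v\}$. The condition holds for two members of $\X(C)$ by (T2) for $C$. It holds for a pair involving $\{v\}$ by the hypothesis of (b).
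\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
Call $W\subseteq V(G)$ \emph{good} if there are tilings $\X_1,\X_2$ of $W$ and disjoint sets $W_1,W_2$ with union $W$ such that
\begin{itemize}
\item[(G1)] $X\cap W_1$ is independent for every $X\in\X_1$, and
\item[(G2)] $G[X\cap W_2]$ has maximum degree at most one for every $X\in\X_2$.
\end{itemize}
It suffices to show that $V(G)$ is good. Indeed, we may then give each $v\in W_i$ the color $(i,\ell)$, where $\ell$ is the label of its tile in $\X_i$. By (T1), adjacent vertices of color $(i,\ell)$ lie in the same tile of $\X_i$. By (G1) and (G2), the $2t$ color classes are as required.

The empty set is good. Let $W$ be a largest good set, and suppose for a contradiction that it has a region $C$. If $C$ does not touch $W$, then by Lemma~\ref{lem:grow}(b) we can add any vertex of $C$ to both tilings as a new tile and put it in $W_1$. This gives a larger good set. So $C$ touches $W$.

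Apply Lemma~\ref{lem:private} to $G[C]$ and the sets $N(X)\cap C$ for $X\in\X_1(C)\cup\X_2(C)$. We obtain a connected set $Y\subseteq C$ that touches all these tiles, an index $i\in\{1,2\}$, and a tile $X_i\in\X_i(C)$ such that exactly one vertex $v$ of $Y$ touches $X_i$. Let $j=3-i$.

Suppose first that $v$ touches every tile in $\X_j(C)$. By Lemma~\ref{lem:grow} we can append $\{v\}$ to $\X_j$ as a new tile, and add $v$ to the tile $X_i$ of $\X_i$. Put $v$ in $W_j$. Both (G1) and (G2) still hold, so $W\cup\{v\}$ is good, a contradiction.

Hence $v$ does not touch some tile $X_j\in\X_j(C)$. As $Y$ is connected and touches $X_j$, there is a shortest path $P$ in $G[Y]$ from $v$ to $N(X_j)$. This path is induced and has at least two vertices. Only its end $v$ touches $X_i$, and only its other end touches $X_j$. We may therefore write $P=p_1\ldots p_k$ with $k\ge2$, in such a direction that
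\[
V(P)\cap N(X_1)=\{p_1\}\qquad\text{and}\qquad V(P)\cap N(X_2)=\{p_k\}.
\]
By Lemma~\ref{lem:grow}(a) we can add $V(P)$ to $X_1$ in $\X_1$, and to $X_2$ in $\X_2$. Let
\[
I=\{p_m: 2\le m\le k \text{ and } k-m \text{ is even}\}.
\]
Put $I$ in $W_1$ and $V(P)\setminus I$ in $W_2$. The set $I$ is independent and avoids $p_1$, so it does not touch $X_1$. Thus (G1) is preserved. The set $V(P)\setminus I$ avoids $p_k$, so it does not touch $X_2$. It spans no edge if $k$ is even, and only the edge $p_1p_2$ if $k$ is odd. Thus (G2) is preserved. It follows that $W\cup V(P)$ is good, a contradiction.
\end{proof}

\section{Odd minors}\label{sec:odd}

In this section we prove Theorem~\ref{thm:odd}. We use the standard description of odd minors by models; see~\cite{GGRSV,KWY}. A \emph{signing} of a set $W\subseteq V(G)$ is a map $\sigma\colon W\to\{+,-\}$. An edge of $G[W]$ is \emph{alternating} if its ends have opposite signs, and \emph{level} otherwise. A non-empty set $X\subseteq W$ is \emph{$\sigma$-connected} if $G[X]$ has a spanning tree consisting of alternating edges. An \emph{odd $K_t$-model} consists of $t$ disjoint sets and a signing $\sigma$ of their union, such that each set is $\sigma$-connected and every two are joined by a level edge. A graph has an \emph{odd $K_t$ minor} if it has such a model.

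\subsection{Proof overview}

We again grow two partitions, and now each carries its own signing. A tile of the second partition has two colors, one for each sign. A tile of the first has a single color, which is used only on positive vertices. This restriction ensures that a vertex which cannot take the color of a tile has a positive neighbor in it, and so supplies a level edge when it is a positive vertex of a new tile.

The price is a parity constraint. A path enters a tile of the first partition through a negative vertex, and its far end must be positive in order to receive the color of that tile. So we need a path of odd length. An induced one may not exist, but three colors are enough for a path with one chord. The next lemma shows that if there is no such path either, then we can start a new tile, using a connected bipartite set in place of a single vertex.

\begin{lemma}\label{lem:parity}
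Let $H$ be a connected graph, let $v\in V(H)$, and let $\N$ be a family of non-empty subsets of $V(H)$. Then at least one of the following holds.
\begin{itemize}
\item[(i)] There is a connected set $B$ containing $v$ such that $H[B]$ is bipartite and every member of $\N$ meets the side of $H[B]$ that contains $v$.
\item[(ii)] There are $N\in\N$ and a path $P$ from $v$ to a vertex $x$, of odd length and with at most one chord, such that $V(P)\cap N=\{x\}$.
\end{itemize}
\end{lemma}

We prove the lemma in Subsection~\ref{sec:parity} and deduce the theorem in Subsection~\ref{sec:oddproof}.

\subsection{Odd paths with at most one chord}\label{sec:parity}

\begin{proof}[Proof of Lemma~\ref{lem:parity}]
Let $B$ be a minimal connected set that contains $v$ and meets every member of $\N$. Let $F=H[B]$, and let $d(u)$ denote the distance from $v$ to $u$ in $F$.

Suppose that $F$ is bipartite. For each $N\in\N$ take a shortest path in $F$ from $v$ to $N\cap B$. If one of these paths has odd length, then (ii) holds. If all have even length, then (i) holds.

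Now suppose that $F$ is not bipartite. Then it has an edge $ab$ with $d(a)=d(b)=k$ for some $k\ge1$. We choose a set $D$, a vertex $x\ne v$ with $F-x$ connected, and an induced path $Q$ from $a$ to $x$ with $V(Q)\subseteq D\cup\{a\}$, as follows.

If $F-a$ is connected, let $D=\emptyset$ and $x=a$, and let $Q$ be the one-vertex path. Otherwise, let $D$ be the vertex set of a component of $F-a$ that does not contain $v$. Choose $x\in D$ with $d(x)$ maximum, and let $Q$ be a shortest path from $a$ to $x$ in $F[D\cup\{a\}]$. All neighbors of $x$ in $F$ lie in $D\cup\{a\}$, so none is farther from $v$ than $x$ is. Hence $x$ lies on no shortest path from $v$ to another vertex, and $F-x$ is connected.

In both cases, every $u\in D$ has $d(u)>k$, and $F$ has no edge between $D$ and $B\setminus(D\cup\{a\})$. By the minimality of $B$, some $N\in\N$ satisfies $N\cap B=\{x\}$.

Let $P_a$ and $P_b$ be shortest paths in $F$ from $v$ to $a$ and to $b$. Both avoid $D$, and $P_b$ avoids $a$. Let $P'$ consist of $P_a$ followed by $Q$. Let $P''$ consist of $P_b$, the edge $ba$, and $Q$. These are paths from $v$ to $x$, and $P'$ is induced. A chord of $P''$ must join $a$ to a vertex $u$ of $P_b-b$. Then $d(u)=k-1$, so there is at most one such chord. The lengths of $P'$ and $P''$ differ by one, and so one of them satisfies (ii).
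\end{proof}

\subsection{Proof of Theorem~\ref{thm:odd}}\label{sec:oddproof}

Fix a non-null graph $G$, and let $t=h_o(G)$. A \emph{signed tiling} of $W\subseteq V(G)$ is a pair $(\X,\sigma)$, where $\sigma$ is a signing of $W$ and $\X$ is a partition of $W$ into $\sigma$-connected tiles. Each tile has a label in $[t]$, subject to the following conditions.
\begin{itemize}
\item[(S1)] Tiles that touch have different labels.
\item[(S2)] For every region $C$ of $W$, every two tiles in $\X(C)$ are joined by a level edge.
\end{itemize}

\begin{lemma}\label{lem:signedgrow}
Let $(\X,\sigma)$ be a signed tiling of $W$, and let $B$ be a subset of a region $C$ of $W$. Suppose that $\sigma$ has been extended to $W\cup B$ so that $B$ is $\sigma$-connected.
\begin{itemize}
\item[(a)] If an alternating edge joins $B$ to a tile $X$, then replacing $X$ by $X\cup B$, with the same label, gives a signed tiling of $W\cup B$.
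\item[(b)] If $B$ is joined by a level edge to every tile in $\X(C)$, then adding $B$ as a new tile, with a suitable label, gives a signed tiling of $W\cup B$.
\end{itemize}
\end{lemma}

\begin{proof}
In (a) the set $X\cup B$ is $\sigma$-connected, and by (S2) every other tile that touches $B$ already touches $X$. In (b) the tiles in $\X(C)$ together with $B$ form an odd model, so $|\X(C)|\le t-1$, and we give $B$ a label not used on $\X(C)$. Thus (S1) holds in both cases.

A region of $W\cup B$ outside $C$ is a region of $W$ that does not touch $B$, and (S2) is inherited. A region inside $C$ is touched only by members of $\X(C)$, possibly enlarged, and in (b) perhaps by $B$. Every two of these are joined by a level edge.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:odd}]
In this proof, call $W\subseteq V(G)$ \emph{good} if there are signed tilings $(\X_1,\sigma_1)$ and $(\X_2,\sigma_2)$ of $W$ and disjoint sets $W_1,W_2$ with union $W$ such that
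\begin{itemize}
\item[(O1)] $\sigma_1$ is positive on $W_1$, and $X\cap W_1$ is independent for every $X\in\X_1$;
\item[(O2)] for every $X\in\X_2$, all edges of $G[X\cap W_2]$ are alternating under $\sigma_2$.
\end{itemize}
When we speak of signs in a tile of $\X_i$, we always refer to $\sigma_i$.

If $V(G)$ is good, color each $v\in W_1$ by the label of its tile in $\X_1$. Color each $v\in W_2$ by the pair consisting of $\sigma_2(v)$ and the label of its tile in $\X_2$. This uses at most $3t$ colors, and it is proper by (S1), (O1) and (O2).

The empty set is good. Let $W$ be a largest good set, and suppose for a contradiction that it has a region $C$. If $C$ does not touch $W$, we can add any vertex of $C$ to both tilings as a new positive tile and put it in $W_1$. So $C$ touches $W$.

\begin{claim}\label{cl:signs}
Let $u\in C$. If $u$ touches a tile of $\X_1$, then it has a positive neighbor in that tile. If $u$ touches a tile of $\X_2$, then it has neighbors of both signs in that tile.
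\end{claim}

\begin{proof}
Suppose that $u$ touches $X\in\X_1$, but only at negative vertices. Set $\sigma_1(u)=+$, add $u$ to $X$, and put $u$ in $W_1$. Since $u$ has no neighbor in $X\cap W_1$, condition (O1) is preserved.

Suppose instead that $u$ touches $X\in\X_2$, but only at vertices of one sign. Give $u$ the opposite sign under $\sigma_2$, add it to $X$, and put it in $W_2$. Then (O2) is preserved.

In either case, we extend the other tiling by choosing a neighbor $w\in W$ of $u$ and adding $u$ to the tile of $w$, with sign opposite to that of $w$. This does not affect the remaining one of (O1) and (O2). By Lemma~\ref{lem:signedgrow}(a), the set $W\cup\{u\}$ is good, a contradiction.
\end{proof}

\begin{claim}\label{cl:path}
Let $X_1\in\X_1$ and $X_2\in\X_2$. Then $G[C]$ contains no path $P$ of odd length, with at most one chord and with ends $x_1$ and $x_2$, such that $V(P)\cap N(X_i)=\{x_i\}$ for $i=1,2$.
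\end{claim}

\begin{proof}
Suppose that $P$ is such a path. Extend $\sigma_1$ so that the signs alternate along $P$ and $x_1$ is negative. As $P$ has odd length, $x_2$ is positive. By Claim~\ref{cl:signs}, an alternating edge joins $x_1$ to $X_1$. So we can add $V(P)$ to $X_1$ by Lemma~\ref{lem:signedgrow}(a).

Let $A$ be the set of positive vertices of $P$. If $P$ has a chord with both ends in $A$, let $q\ne x_2$ be an end of it and let $I=A\setminus\{q\}$. Otherwise let $I=A$. Then $I$ is independent, $x_2\in I$ and $x_1\notin I$. The graph $G[V(P)\setminus I]$ is a forest: in the first case all its edges contain $q$, and in the second it has at most one edge.

Extend this forest to a spanning tree of $G[V(P)]$, and extend $\sigma_2$ so that all edges of this tree are alternating. By Claim~\ref{cl:signs}, the vertex $x_2$ has neighbors of both signs in $X_2$. So we can add $V(P)$ to $X_2$ by Lemma~\ref{lem:signedgrow}(a).

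Put $I$ in $W_1$ and $V(P)\setminus I$ in $W_2$. The set $I$ is independent, is positive under $\sigma_1$, and does not touch $X_1$, so (O1) is preserved. The set $V(P)\setminus I$ does not touch $X_2$, and all edges inside it are alternating under $\sigma_2$, so (O2) is preserved. Hence $W\cup V(P)$ is good, a contradiction.
\end{proof}

By Lemma~\ref{lem:private}, there are a connected set $Y\subseteq C$ touching every tile in $\X_1(C)\cup\X_2(C)$, an index $i\in\{1,2\}$, and a tile $X_i\in\X_i(C)$ such that exactly one vertex $v$ of $Y$ touches $X_i$. Let $j=3-i$. Apply Lemma~\ref{lem:parity} to $G[Y]$, the vertex $v$, and the sets $N(X)\cap Y$ for $X\in\X_j(C)$. Outcome (ii) is excluded by Claim~\ref{cl:path}. So there is a connected set $B\subseteq Y$ containing $v$ such that $G[B]$ is bipartite and the side $B'$ containing $v$ touches every tile in $\X_j(C)$.

Extend $\sigma_j$ to be positive on $B'$ and negative on $B\setminus B'$, and extend $\sigma_i$ in the opposite way. Under both signings every edge of $G[B]$ is alternating. By Claim~\ref{cl:signs}, a vertex of $C$ has a positive neighbor in every tile that it touches, in either tiling. So under $\sigma_j$ a level edge joins $B$ to every tile in $\X_j(C)$, and under $\sigma_i$ an alternating edge joins $v$ to $X_i$. By Lemma~\ref{lem:signedgrow}, we can add $B$ to $\X_j$ as a new tile, and add $B$ to the tile $X_i$ of $\X_i$.

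Put $B'$ in $W_j$ and $B\setminus B'$ in $W_i$. The set $B'$ is independent, is positive under $\sigma_j$, and lies in the new tile of $\X_j$. The set $B\setminus B'$ is independent, is positive under $\sigma_i$, and does not touch $X_i$. Thus (O1) and (O2) are preserved, and $W\cup B$ is good. This contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:alg}]
The proof above turns any good set other than $V(G)$ into a larger one, so it reaches $V(G)$ from the empty set in at most $|V(G)|$ steps. In Lemmas~\ref{lem:private} and~\ref{lem:parity}, minimality is used only to say that no single vertex can be deleted. The required sets can therefore be found greedily, and each step takes polynomial time.

We do not need to know $h_o(G)$. In Lemma~\ref{lem:signedgrow}(b), label the new tile $B$ with the least positive integer not used on $\X(C)$, and let $t$ be the largest label ever used. The final coloring has at most $3t$ colors. When the label $t$ is first used, we have $|\X(C)|\ge t-1$, so $\X(C)\cup\{B\}$ contains an odd $K_t$-model, which we record.
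\end{proof}

\section{Concluding remarks}\label{sec:conc}

\paragraph*{Strengthenings.}
For each kind of model, consider the least $C$ such that the chromatic number of every graph is at most $C$ times the order of its largest model. The table summarizes what is now known about $C$. The lower bound in the last column is inherited from the first.

\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{lccc}
\hline
 & Ordinary & Odd & Weakly dominating\\
\hline
Lower bound & $3/2$ (see~\cite{PW}) & $3/2$~\cite{KSSW} & $3/2$\\
Previous upper bound & $30$~\cite{PW} & $60$~\cite{PW,Ste} & none\\
This paper & $\mathbf{3}$ & $\mathbf{3}$ & $\mathbf{3}$\\
\hline
\end{tabular}
\end{center}

Our method does not settle whether a linear bound holds for dominating models, a question discussed in~\cite{NS}. The root of a tile touches all the earlier tiles that matter, but the paths that the tile absorbs later need not. Nor does the method apply directly to list coloring, since it uses the same one or two colors throughout a tile.

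\paragraph*{The constant.}
Steiner has conjectured that $\chi(G)\le\lceil\frac32h(G)\rceil$ (see~\cite[Section~1.1]{PW}), and we do not resolve this. In Section~\ref{sec:two}, the step from $2h(G)$ to $3h(G)$ colors is caused only by paths with an odd number of vertices, and by a single edge on each of them. A better choice of path does not always avoid this. For example, let the region consist of two triangles $muu'$ and $mww'$ sharing the vertex $m$. Let the tiles of $\X_1$ have neighborhoods $\{u\}$, $\{u'\}$, $\{w,w'\}$ in it, and let those of $\X_2$ have neighborhoods $\{w\}$, $\{w'\}$, $\{u,u'\}$. Then no vertex can start a new tile, and every path of the kind used in the proof has three vertices. It would be very interesting to know whether $\chi(G)\le 2h(G)$ nevertheless holds for every graph $G$.

\end{document}
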